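# Exact ground states of the Sherrington–Kirkpatrick spin glass in time $\exp(N^{13/18+o(1)})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ground states of large Sherrington–Kirkpatrick systems are found in practice by repeating a fast stochastic procedure, such as the shake-ups of hysteretic optimization, and the error rate is estimated empirically. We give a method of this kind whose error rate can be proved. Each trial perturbs the couplings at random and runs one message passing sweep. For Gaussian couplings, $\exp(N^{13/18+o(1)})$ trials find the exact ground state of $N$ spins, with failure probability at most $2\exp(-N^{4/9})$. The method uses polynomial memory and no precomputed data.

Keywords: optimization, spin glass, message passing, optimal transport

## 1 Introduction

A procedure that ends in a low-lying state becomes an exact method under repetition, provided each repetition has a large enough chance of ending in the ground state. Hysteretic optimization [1] is used in this way. Pál [2] gave numerical evidence that it solves Sherrington–Kirkpatrick (SK) instances of up to about 2000 spins, and it was studied further in Ref. [3]. Pál pointed out that agreement between repeated runs is not a proof, since some ground states might be too hard to appear in any run. The growth of the necessary effort with $N$ also remained unknown.

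The rigorous running times we know of for the exact problem are exponential. Montanaro [4] proved that branch and bound solves most instances in time $2^{0.451N}$, or $2^{0.226N}$ on a quantum computer. Approximation is much better understood. Incremental message passing [5, 6] approaches the optimal energy per spin under a hypothesis of full replica symmetry breaking, which Lopatto has since proved [7]. Herman, Chakrabarti, Kim and Ozgul [8], using a construction of Reeves [9], reduced the error in the total energy to $O(\sqrt N\log N)$ in polynomial time. This accuracy is far from identifying the ground state.

We prove that the exact ground state can be found in time $\exp(N^{13/18+o(1)})$. The proof compares the law of the couplings given the ground state with their law given the output of a sweep. We show that the squared transport distance between these laws is at most $N^{4/9+o(1)}$, after a mild reweighting of the second. A small random perturbation of the couplings then bridges the distance.

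Section 2 describes the algorithm. Section 3 develops the estimates that control its success probability, Section 4 derives the results, and Section 5 concludes.

## 2 The algorithm

A ground state maximizes
$$H_J(\sigma)=\tfrac12\,\sigma\cdot J\sigma,\qquad \sigma\in\{\pm1\}^N .$$
Here $J$ is a GOE matrix, with variance $1/N$ off the diagonal and $2/N$ on it. The diagonal shifts all energies equally, and the algorithm may draw it itself. In the norm $\|J\|^2=\frac N2\|J\|_F^2$, the matrix $J$ is a standard Gaussian vector. We count real arithmetic operations, elementary functions and random draws at unit cost. Put
$$k=\lceil N^{4/9}\rceil,\qquad \beta=N^{5/18},\qquad s=N^{-5/18}.$$

A *program* consists of numbers $\delta_j>0$, numbers $c_j$ and odd functions $m_j$, for $1\le j\le k$. A *sweep* on $J$ starts from $X_0=M_0=0$ and a standard Gaussian $g_1\in\mathbb R^N$. Step $j$ computes
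$$X_j=X_{j-1}+c_jM_{j-1}+\sqrt{\delta_j}\,g_j,\qquad M_j=m_j(X_j), \tag{1}$$
$$g_{j+1}=\sqrt N\,P_j^\perp Jv_j+P_j\xi_j . \tag{2}$$
The function $m_j$ acts on each coordinate. The vectors $v_1,\dots,v_j$ are the Gram–Schmidt orthonormalization of $M_1,\dots,M_j$, with a random new direction in a degenerate case. The matrix $P_j$ projects on their span, and the $\xi_j$ are fresh standard Gaussian vectors. The sweep outputs independent spins with means $\tanh\beta X_k$. This is incremental message passing with the matrix update of Refs. [8, 9].

A *trial* has three steps.

1. Draw $\lfloor\sqrt N\rfloor$ random bits and read them as a program with piecewise polynomial $m_j$ of a fixed degree. Discard invalid strings.
2. Draw a GOE matrix $G$ and form $J^s=\sqrt{1-s}\,J+\sqrt s\,G$.
3. Run the sweep on $J^s$.

The algorithm repeats independent trials and keeps the output with the largest $H_J$. A trial costs $O(kN^2)$ operations.

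It is useful to regard the sweep as reading $J$ in blocks. For $j<k$ let $b_j=(z_j,g_{j+1})$, where $z_j=\sqrt{N/2}\;v_j\cdot Jv_j$. Let $b_k=W$ be the compression of $J$ to the range of $P_{k-1}^\perp$, completed with independent GOE entries. Then
$$J=\sum_{j<k}\frac{\sqrt2\,z_jv_jv_j^T+v_j(P_j^\perp g_{j+1})^T+(P_j^\perp g_{j+1})v_j^T}{\sqrt N}+P_{k-1}^\perp WP_{k-1}^\perp . \tag{3}$$
By orthogonal invariance, the blocks of a GOE matrix are independent and standard Gaussian. This holds for any orthonormal $v_j$ chosen using only earlier blocks and information independent of $J$.

## 3 Estimation of the success probability

We write $a\lesssim b$ if $a\le C_\varepsilon N^\varepsilon b$ for every $\varepsilon>0$, and $a=O^*(b)$ if $|a|\lesssim b$. For random $a$ we allow an exceptional event of probability below every power of $N$. All our variables have polynomially bounded moments, so such bounds pass to expectations. We write $S$ for Shannon entropy and $\mathrm{KL}(\rho)$ for entropy relative to the standard Gaussian.

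**The Parisi solution.** Let $\mu$ be the Parisi measure at inverse temperature $\beta$, put $\gamma(t)=\beta\mu([0,t])$, and let
$$\partial_t\Phi+\tfrac12(\Phi''+\gamma\Phi'^2)=0,\qquad \Phi(1,x)=\beta^{-1}\log2\cosh\beta x .$$
Primes denote derivatives in $x$. We use two recent theorems.

* **Lopatto [7, Theorem 1.1].** For every $\beta>1$ the support of $\mu$ is an interval $[0,q]$ with $0<q<1$. The measure has a smooth density on $[0,q)$ and an atom at $q$.
* **Aronow and Lopatto [10, Theorem 1.3].** If $e_*=\lim N^{-1}\mathbb E\max H_J$, then $\mathbb E\max H_J\ge Ne_*-CN^{1/3}$.

Put $m=\Phi'$ and $u=\Phi''>0$. Let $dX=\gamma m\,dt+dB$ on $[0,q]$ with $X_0=0$, and write $M_t,u_t$ for $m,u$ along this diffusion. Then
$$dM=u\,dB,\qquad du=-\gamma u^2dt+u'dB,$$
with $M_q=\tanh\beta X_q$ and $u_q=\beta(1-M_q^2)$. At time $q$ draw a spin $\sigma$ with conditional mean $M_q$.

The optimality condition $\mathbb EM_t^2=t$ holds on the support of $\mu$ [11]. Hence, for $t\le q$,
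$$\mathbb Eu_t^2=1,\qquad u_t=\mathbb E\Big[\int_t^q\gamma u^2\,d\tau+\beta(1-M_q^2)\,\Big|\,X_t\Big],\qquad \mathbb Eu_t=\chi(t):=\int_t^1\gamma . \tag{4}$$
Let $\mathcal E(t)=\int_0^t\chi$. The number $\mathcal E(1)=\frac\beta2(1-\int t^2d\mu)$ is the derivative in $\beta$ of the limiting pressure [12], so it is at most $e_*$. Therefore
$$\mathbb E\max H_J\ge N\mathcal E(q)-CN^{1/3}. \tag{5}$$

Since $\beta$ grows with $N$, we need uniform bounds on this solution.

**Lemma 1.** For $t\le q$, $d=1-t$ and all $x$:

(a) $\beta^{-2}\le1-q\lesssim\beta^{-2}$, $\ \chi\lesssim d^{1/2}$ and $\gamma\lesssim d^{-1/2}$.

(b) $|\partial_x^nm|\lesssim d^{-n/2}$ for each fixed $n$, and $1-|m|\le Ce^{-|x|}$.

(c) $d^{1/2}|u'|+d|u''|\lesssim u+N^{-100}$.

(d) $d\gamma/dt\lesssim d^{-3/2}$ for $t<q$.

*Proof.* (a) First, $1=\mathbb Eu_q^2\le\beta^2(1-q)$. Next,
$$\int_t^q\chi=\mathbb E[(\sigma-\operatorname{sgn}M_t)(B_q-B_t)]\lesssim d^{3/2},$$
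because $\sigma\ne\operatorname{sgn}M_t$ has probability at most $d/2$. Since $\chi$ is decreasing and at most 1, applying this at time $1-2d$ gives $\chi(t)\lesssim d^{1/2}$. The rest follows from $\gamma(t)d\le\chi(t)$ and $\chi(q)=\beta(1-q)$.

(b) On $[t,t+d/2]$ we have $\gamma\lesssim d^{-1/2}$. Rescale space by $\min(\sqrt{d/2},1/\sup\gamma)$ and time by its square. The equation $\partial_tm+\frac12m''+\gamma mm'=0$ then holds for unit time with $\gamma\le1$ and $|m|\le1$. Interior parabolic estimates bound all space derivatives.

For $x>0$, the value $m(t,x)$ is the mean of $\tanh\beta X_q$ started from $x$. The drift is nonnegative on the positive half-line, so $1-m\le4e^{-x^2/8}+2e^{-\beta x}$.

(c) In the rescaled variables, $u$ is a bounded positive solution of
$$\partial_tu+\tfrac12u''+(\gamma m)u'+(\gamma u)u=0$$
on $[0,\frac12]$, and the coefficients have bounded space derivatives. The Feynman–Kac and Girsanov formulas express $u$ as a Brownian average of $u(\frac12,\cdot)$, with a weight whose positive and negative moments are all bounded. Hölder's inequality gives $u(\tau,y)\le C_\varepsilon u(0,x)^{1-\varepsilon}$ for $\tau\le\frac14$ and $|y-x|\le1$. Interior estimates on this cylinder give (c).

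(d) Differentiating $\mathbb Eu^2=1$ gives $\gamma=\mathbb Eu'^2/(2\mathbb Eu^3)$. By Cauchy–Schwarz, $1/\mathbb Eu^3\le\chi$. By Itô's formula, $\mathbb Eu'^2$ and $\mathbb Eu^3$ have time derivatives
$$\mathbb E[u''^2-6\gamma uu'^2]=O^*(d^{-2}),\qquad 3\mathbb E[uu'^2-\gamma u^4]=O^*(d^{-3/2}).$$
The quotient rule gives (d). ∎

**The reference matrix.** Let $h=k^{-1}\arcsin\sqrt q$ and
$$t_j=\sin^2(jh),\qquad d_j=1-t_j,\qquad \delta_j=t_j-t_{j-1}=\sin h\,\sin((2j-1)h).$$
Let $\gamma_j$ be the average of $\gamma$ on $[t_{j-1},t_j]$. Put $\gamma_0=0$, $\gamma_{k+1}=\beta$ and $\lambda_j=\gamma_{j+1}-\gamma_j\ge0$. Neighbouring $d_j$ are comparable, since $\sqrt{d_j}\ge1/\beta\gg h$. Direct summation gives
$$\delta_j\lesssim\frac{\sqrt{d_j}}k,\quad\sum_j d_j^{-1/2}\lesssim k,\quad\sum_j(\sqrt{\delta_{j+1}}-\sqrt{\delta_j})^2\lesssim k^{-2},\quad\sum_{j=0}^k\lambda_j\sqrt{d_j}\lesssim1 . \tag{6}$$
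The last bound uses summation by parts and Lemma 1(a). By Lemma 1(d), $\gamma$ varies by $O^*(1/(kd_j))$ within step $j$.

The *reference program* has these $\delta_j$, with $c_j=\gamma_j\delta_j$ and $m_j=m(t_j,\cdot)$. Take $N$ independent copies of $(X,\sigma)$. From now on $X_j,M_j$ are the vectors of their values at time $t_j$, and $\sigma$ is the vector of spins. Define $g_j$ by (1). Independently, take $W$ from the GOE and
$$z_j\sim\mathcal N(\zeta_j,1),\qquad \zeta_j=\sqrt{N/2}\;\gamma_j\delta_j .$$
We call this the *reference law*, and we let $A$ be the right side of (3).

Standard Gaussian blocks correspond to $\zeta_j=0$ and to a drift in which $M$ is frozen during each step. By Girsanov's formula, the relative entropy of the reference law with respect to the law of a sweep on a GOE matrix is
$$\lesssim N\sum_j\delta_j^2/d_j\lesssim N/k . \tag{7}$$

Put $M_{k+1}=\sigma$ and $D_l=M_l-M_{l-1}$. A *branch at $j$* is a second continuation of the diffusions from $X_j$, driven by independent Brownian motions. We mark its quantities with a tilde.

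**Lemma 2.** Orthonormalize the list $D_1,\dots,D_k$, or the list $D_1,\dots,D_{k-1},\tilde D_{j+1},\dots,\tilde D_k$. Write a member belonging to step $l$ as $rv+p$, where $v$ is the new unit vector and $p$ is the projection on the earlier members. Then, with $\delta=\delta_l$ and $d=d_l$,
$$|p|^2\lesssim\frac{\delta k}{\sqrt d},\qquad \|v\|_\infty\lesssim\frac1{\sqrt{Nd}},\qquad \frac r{\sqrt{N\delta}}=1+O^*\Big(\frac1{\sqrt{Nd}}\Big),\qquad\frac{\mathbb Er}{\sqrt{N\delta}}=1+O^*\Big(\frac k{N\sqrt d}\Big).$$

*Proof.* Given the past, the coordinates of a member are independent, centred and sub-Gaussian with variance parameter $O^*(\delta/d)$. Their unconditional variance is $\delta$, and different members are uncorrelated.

Divide each member by $\sqrt{N\delta}$. By Bernstein's inequality, the Gram matrix entry for steps $l,l'$ differs from that of the identity by $O^*((N\max(d_l,d_{l'}))^{-1/2})$. By (6) these errors have row sums $O^*(k/\sqrt N)$, so the spectrum lies in $[\frac12,2]$. Hence
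$$|p|^2\lesssim\delta\sum_{l'}(d\,d_{l'})^{-1/2}\lesssim\delta k/\sqrt d.$$
The claims on $r$ follow from $r^2=|rv+p|^2-|p|^2$ and $d^{-1/2}\le k\le\sqrt N$. Finally, each coordinate of $rv$ is a linear form in the member, with a coefficient vector of norm at most 1 fixed by the past. This bounds $\|v\|_\infty$. ∎

**Coupling the reference matrix to the true one.** Let $(J,\sigma)$ be any pair with $J$ from the GOE and $\sigma$ uniform. We construct a copy of the reference law with the same $\sigma$.

Draw $g_1$ from its reference law given $\sigma$. Once $v_j$ is known, read the block $b_j^*$ from $J$ in that direction, as in Section 2. Let $\rho_j^*$ be its law given $\sigma$, $g_1$ and the earlier blocks. Let $\rho_j$ be the reference law of $b_j$ given $\sigma,g_1,b_1,\dots,b_{j-1}$. Define $b_j$ as the image of $b_j^*$ under the optimal quadratic transport from $\rho_j^*$ to $\rho_j$, and continue (1) with $b_j$. Treat the last block in the same way.

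The unstarred blocks have exactly the reference law and give $A$ through (3). The starred blocks give $J$, with the same $v_j$. Put
$$\Delta=J-A,\qquad \mathcal C=\tfrac12\sum_{j<k}\mathbb E|b_j^*-b_j|^2+\mathbb E\,\mathrm{KL}(\rho_k^*).$$

We use the following inequality of Cordero-Erausquin [13]. Suppose $\rho$ has density $e^f$ relative to the standard Gaussian, with $\nabla f$ bounded, and $(b,b^*)$ is an optimal coupling of $\rho$ and $\rho^*$. Then
$$\mathrm{KL}(\rho^*)\ge\mathrm{KL}(\rho)+\mathbb E\,\nabla f(b)\cdot(b^*-b)+\tfrac12\mathbb E|b^*-b|^2 . \tag{8}$$
The case $f=0$ is Talagrand's inequality [14], whose proof also uses a successive coupling. Together with (3), that case gives
$$\mathbb E\|\Delta\|^2\le2\mathcal C . \tag{9}$$

**Lemma 3.** For every such pair,
$$S(\sigma|J)+\mathcal C+\frac N2\sum_{l=1}^k\gamma_l^2\delta_l^2\le\sum_{j=0}^k\lambda_j\,\mathbb E[H_\Delta(M_j)-H_\Delta(\sigma)]+O^*(k+\sqrt{k\mathcal C}).$$

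*Proof.* For fixed $\sigma$ and $g_1$, our reading procedure would turn a GOE matrix into standard Gaussian blocks. By data processing and the chain rule, $\sum_j\mathbb E\,\mathrm{KL}(\rho_j^*)$ is therefore at most the mutual information of $J$ and $\sigma$. Let $f_j$ be the log density of $\rho_j$. Then (8) gives
$$N\log2-S(\sigma|J)\ge\sum_{j<k}\mathbb E\,\mathrm{KL}(\rho_j)+\sum_{j<k}\mathbb E\,\nabla f_j\cdot(b_j^*-b_j)+\mathcal C . \tag{10}$$

*The entropy term.* The first sum equals
$$S(\sigma|X_1)-S(\sigma|X_k)+\tfrac12\sum_{j<k}\zeta_j^2+\sum_{l=2}^k\mathbb E\,\mathrm{KL}(g_l\mid X_{l-1}).$$
Here $S(\sigma|X_1)\ge N(\log2-t_1)$ and $S(\sigma|X_k)\lesssim Nd_k\lesssim k$. In one coordinate,
$$\sqrt{\delta_l}\,g_l=B_{t_l}-B_{t_{l-1}}+\int_{t_{l-1}}^{t_l}\gamma\,(M_\tau-M_{t_{l-1}})\,d\tau .$$
Since $\gamma$ increases and $\gamma u\lesssim1/d_l$, the conditional variance $V$ of this coordinate of $g_l$ satisfies
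$$V\ge1+\gamma_l\delta_lu_{t_{l-1}}\big(1-O^*(\delta_l/d_l)\big).$$
Its relative entropy is at least $\frac12(V-1-\log V)$. By (4), this has mean at least $\frac14\gamma_l^2\delta_l^2(1-O^*(\delta_l/d_l))$. The errors and the two missing end terms total $O^*(N/k^2)$. Thus
$$\sum_{j<k}\mathbb E\,\mathrm{KL}(\rho_j)\ge N\log2+\frac N2\sum_l\gamma_l^2\delta_l^2-O^*(k). \tag{11}$$

*The gradient.* Clearly $\partial_zf_j=\zeta_j$. Put $w_j=\sum_{l=j+1}^{k+1}\gamma_lD_l$. We claim that
$$\sum_{j<k}\mathbb E\Big|\nabla_gf_j-\sqrt{\delta_{j+1}}\;\mathbb E[w_j\mid X_j,X_{j+1},\sigma]\Big|^2\lesssim k. \tag{12}$$

Consider one coordinate and the step $[t,t']=[t_j,t_{j+1}]$, of length $\delta$. By Girsanov's formula and the Parisi equation, the transition density is the heat kernel times the mean of $\exp\int\gamma\,d\Phi$ over a Brownian bridge. Conditioning on $\sigma$ multiplies it by $(1+\sigma M_{t'})/(1+\sigma M_t)$. Integrate by parts in the exponent and differentiate in the end point. The corresponding coordinate of $\nabla_gf_j/\sqrt\delta$ is
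$$\gamma_{j+1}(M_{t'}-M_t)+\mathbb E\Big[\int_{(t,t')}\frac{\tau-t}\delta(M_{t'}-M_\tau)\,d\gamma(\tau)\,\Big|\,X_t,X_{t'}\Big]+\frac{\sigma u_{t'}}{1+\sigma M_{t'}} .$$
This is bounded, because (4) gives $u\le\beta(1-m^2)$. The middle term has mean square $O^*(\delta/(kd_j)^2)$.

Let $\bar\gamma$ be the step function with values $\gamma_l$. Bayes' rule and (4) give, in this coordinate,
$$\mathbb E[w_{j+1}\mid X_{t'},\sigma]=\frac{\sigma(u_{t'}-e)}{1+\sigma M_{t'}},\qquad e=\int_{t'}^q(\gamma-\bar\gamma)\,\mathbb E[u_\tau^2|X_{t'}]\,d\tau .$$
On each step $\gamma-\bar\gamma$ has mean zero and size $O^*(1/(kd))$. By Lemma 1(c), $\mathbb E[u_\tau^2|X_{t'}]$ has logarithmic derivative $O^*(1/d)$. Hence
$$|e|\lesssim k^{-2}\int_{t'}^q(1-\tau)^{-3/2}\,\mathbb E[u_\tau^2|X_{t'}]\,d\tau .$$
We have suppressed the negligible additive term from Lemma 1(c), which is harmless below because $|e|\le\beta(1-M_{t'}^2)$ always.

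The right side has mean $O(\beta/k^2)$ and is at most $(1-M_{t'}^2)\beta^3/k^2$. So $\sigma e/(1+\sigma M_{t'})$ has mean square $\mathbb E[e^2/(1-M_{t'}^2)]\lesssim\beta^4/k^4$. Summing over coordinates and steps bounds the left side of (12) by $O^*(N\beta^4/k^4)=O^*(N^{1/3})$.

*Comparison with the energies.* Put $\Gamma=\sum_j\lambda_j(\sigma\sigma^T-M_jM_j^T)$. By (3), $\frac12\operatorname{tr}\Gamma\Delta$ is linear in the differences $b_j^*-b_j$. For $j<k$ the coefficient is
$$\Big(\frac{v_j\cdot\Gamma v_j}{\sqrt{2N}},\ \frac{P_j^\perp\Gamma v_j}{\sqrt N}\Big). \tag{13}$$
The coefficient of the last block has norm $\|P_{k-1}^\perp\Gamma P_{k-1}^\perp\|_F/\sqrt{2N}\lesssim\beta d_k\sqrt N\lesssim\sqrt k$.

Let $r_j=v_j\cdot M_j$ and $R_l=M_l-M_j$. Summation by parts gives
$$\Gamma v_j=\gamma_jr_jM_j+r_jw_j+(v_j\cdot w_j)M_j+Z_j,\qquad Z_j=\sum_{l>j}\gamma_l(R_lR_l^T-R_{l-1}R_{l-1}^T)v_j .$$
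For $j\le l\le k$ we have $|\sigma-M_l|^2\lesssim Nd_l$ and $|R_l|^2\lesssim Nd_j$. Lemma 2 gives $\mathbb E(v_j\cdot(\sigma-M_l))^2\lesssim d_l/d_j$. Thus $(R_{k+1}R_{k+1}^T-R_lR_l^T)v_j$ has $L^2$ norm $O^*(\sqrt{Nd_l})$. Summing by parts again and using (6) and Lemma 2, we obtain
$$\mathbb E|Z_j|^2\lesssim N,\qquad|w_j|^2\lesssim N,\qquad\mathbb E|P_jw_j|^2\lesssim k/d_j .$$
It follows that (13) differs from $(\zeta_j,\sqrt{\delta_{j+1}}\,w_j)$ by a vector of mean square
$$\lesssim1+k\delta_j/d_j+N(\sqrt{\delta_{j+1}}-\sqrt{\delta_j})^2 .$$
These quantities sum to $O^*(k)$.

The difference $b_j^*-b_j$ is known before $X_{j+2}$ is drawn. When it is paired with $w_j$, we may therefore replace $w_j$ by the conditional mean in (12). By Cauchy–Schwarz, the second sum in (10) is $\frac12\mathbb E\operatorname{tr}\Gamma\Delta+O^*(\sqrt{k\mathcal C})$. Together with (11), this proves the lemma. ∎

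**Energies under the reference law.** Stopping the increments abruptly at $M_j$ loses energy of order $N\delta_j\chi(t_j)$. We reduce the loss by averaging. Choose either
$$n_j=\lceil N^{1/9}\sqrt{d_j}\,\rceil\ \text{ for all }j,\qquad\text{or}\qquad n_j=1\ \text{ for all }j. \tag{14}$$
Define
$$\bar M_j=\frac1{n_j}\sum_{l=j}^{j+n_j-1}M_l=\sum_l\psi_lD_l,\qquad \bar t_j=\sum_l\psi_l^2\delta_l .$$
The weights $\psi_l$ depend on $j$ and fall linearly from 1 to 0. The steps with $0<\psi_l<1$ cover a time $\omega\lesssim d_jN^{-1/3}$, and on them $d_l$ is comparable to $d_j$. Put
$$\Theta_j=\mathbb EH_J(\bar M_j)+N\big(\mathcal E(q)-\mathcal E(\bar t_j)\big)-\mathbb EH_J(\sigma).$$

**Lemma 4.** With $K=k+\max_jN\sqrt{d_j}/(kn_j)$,
$$S(\sigma|J)+\mathcal C\le\sum_{j=0}^k\lambda_j\Theta_j+O^*(K+\sqrt{k\mathcal C}).$$

*Proof.* First we replace $M_j$ by $\bar M_j$ in Lemma 3. Expand $\sum_j\lambda_j(\bar M_j\bar M_j^T-M_jM_j^T)$ in the matrices $D_lD_{l'}^T$, and let $L=\max(l,l')$. Only indices with $j<L<j+n_j$ contribute, so the coefficient is $O^*(N^{-1/3}d_L^{-1/2})$. By the Gram matrix bound in Lemma 2, the Frobenius norm is $O^*(N^{2/3})$. By (9), the replacement costs $O^*(N^{1/6}\sqrt{\mathcal C})$.

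It remains to bound $\mathbb E[H_A(\sigma)-H_A(\bar M_j)]$. We count $W$ and all $z_l$ as part of the past, and we do not condition on $\sigma$. By (7) and Talagrand's inequality, $A$ can be coupled to a GOE matrix at mean square Frobenius distance $O^*(1/k)$. This gives $\mathbb E\|A\|_{\rm op}^2\lesssim1$ and
$$\big|\mathbb E\,D_{k+1}\cdot AD_{k+1}\big|=\Big|\mathbb E\sum_iA_{ii}(1-M_{k,i}^2)\Big|\lesssim\sqrt N d_k+\sqrt{Nd_k/k}\lesssim k\sqrt{d_k}.$$
By the martingale property, the only other nonzero terms are
$$\kappa_l=\mathbb E\,D_{l+1}\cdot AD_l\quad(1\le l<k),\qquad \nu_l=\mathbb E\,D_l\cdot AD_l\quad(1\le l\le k).$$
With $\eta_l=\delta_lk/\sqrt{d_l}$, we claim that
$$\kappa_l=N\sqrt{\delta_l\delta_{l+1}}\,\chi(t_l)+O^*(\eta_l),\qquad\nu_l\le N\gamma_l\delta_l^2+O^*(\eta_l). \tag{15}$$

For the first claim, (3) gives $\kappa_l=N^{-1/2}\mathbb E[r_l\,D_{l+1}\cdot P_l^\perp g_{l+1}]$. In one coordinate, Itô's formula gives
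$$\mathbb E\big[\sqrt{\delta_{l+1}}\,g_{l+1}D_{l+1}\big]=\int_{t_l}^{t_{l+1}}\big(\chi(\tau)+(\tau-t_l)\gamma(\tau)\big)d\tau=\delta_{l+1}\chi(t_l)+O^*\Big(\frac{\delta_l^2}{kd_l}\Big).$$
The sum $D_{l+1}\cdot g_{l+1}$ has standard deviation $O^*(\sqrt{N\delta_l})$. Also $|D_{l+1}\cdot P_lg_{l+1}|\le|P_lD_{l+1}||P_lg_{l+1}|$, and conditional independence gives $\mathbb E|P_lg_{l+1}|^2\lesssim k$. The first claim now follows from Lemma 2 and $N\le k^3$.

For the second claim write $D=D_l=rv+p$, so that
$$D\cdot AD=r^2\,v\cdot Av+2D\cdot Ap-p\cdot Ap .$$
The first term has mean at most $N\gamma_l\delta_l^2$, and the last has mean $O^*(\eta_l)$. In the middle term, $Ap=\sum_{l'<l}(v_{l'}\cdot D)Av_{l'}$. Each $Av_{l'}$ is fixed by the past, apart from the part $P_{l-1}^\perp g_l/\sqrt N$ of $Av_{l-1}$.

Let $V_i$ be the conditional variances of the coordinates of $D$. For any vector $a$ fixed by the past,
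$$\big|\mathbb E[(a\cdot D)(v_{l'}\cdot D)\mid\text{past}]\big|\le|a|\,\|v_{l'}\|_\infty\Big(\sum_iV_i^2\Big)^{1/2}\lesssim\frac{|a|\,\delta_l}{\sqrt{d_ld_{l'}}}.$$
These contributions sum to $O^*(\eta_l)$. The remaining one is $N^{-1/2}\mathbb E[(D\cdot P_{l-1}^\perp g_l)(v_{l-1}\cdot D)]$. Its second factor is centred and at most $|p|$ in size, so we may subtract the constant $\mathbb E\,D\cdot g_l$ from the first. The bounds just used for $\kappa_l$ then give $O^*(\eta_l)$. This proves (15).

Set $\kappa_0=\kappa_k=0$. We have $\sqrt{\delta_l\delta_{l+1}}\le h\sin2lh$. The trapezoid rule for $\chi(\sin^2\phi)\sin2\phi$, with Lemma 1(d), gives
$$\tfrac12(\kappa_{l-1}+\kappa_l)\le N\int_{t_{l-1}}^{t_l}\chi+O^*(\eta_l).$$
Up to the term in $D_{k+1}$, the difference $\mathbb E[H_A(\sigma)-H_A(\bar M_j)]$ equals
$$\tfrac12\sum_l(1-\psi_l^2)(\kappa_{l-1}+\kappa_l+\nu_l)+\tfrac12\sum_l(\psi_l-\psi_{l+1})^2\kappa_l .$$
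Moreover $\sum_l\psi_l^2\int_{t_{l-1}}^{t_l}\chi=\mathcal E(\bar t_j)+O^*(\omega^2/\sqrt{d_j})$. The difference is therefore at most
$$N\big(\mathcal E(q)-\mathcal E(\bar t_j)\big)+\frac N2\sum_{l>j}\gamma_l\delta_l^2+O^*(K\sqrt{d_j}).$$
Multiply by $\lambda_j$ and sum. The middle term becomes $\frac N2\sum_l\gamma_l^2\delta_l^2$, which cancels the same term in Lemma 3. ∎

**Energies under the true couplings.** We bound $\Theta_j$ in two ways. The first completes $M_j$ to a spin configuration that competes with $\sigma$.

**Lemma 5.** Suppose $n_j=1$, and let $K_j=k+N\sqrt{d_j}/k$. From $(J,\sigma)$ and independent randomness one can construct $\tilde\sigma\in\{\pm1\}^N$ such that $\mathbb E|\tilde\sigma-\sigma|^2\le4Nd_j$ and
$$\Theta_j\le\mathbb E[H_J(\tilde\sigma)-H_J(\sigma)]+O^*\big(\sqrt{d_j}\,(K_j+\sqrt{K_j\mathcal C})\big).$$

*Proof.* Include $\sigma,g_1,b_1^*,\dots,b_{k-1}^*$ in the past. Then $Jv_1,\dots,Jv_{k-1}$ are known. Start a branch at $j$, driving its first step with fresh noise.

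For $l>j$, orthonormalize $\tilde D_l$ as in Lemma 2 and read a block from $J$ in the new direction. Transport first its scalar and then its vector optimally to standard Gaussians, conditionally on everything earlier. Use the transported vector as the next normalized Brownian increment, and fill in an independent bridge. Finally draw $\tilde\sigma$ with independent coordinates of mean $\tilde M_k$. For $j=k$ only this last draw is made.

This branch has exactly the law considered in Lemma 2, and the bound on $|\tilde\sigma-\sigma|$ follows. The new blocks depend on $J$ only through $b_k^*$, and they would be standard Gaussian if $b_k^*$ were a GOE matrix. By the chain rule and Talagrand's inequality, their displacements $e_l$ satisfy
$$\sum_l\mathbb E|e_l|^2\le2\,\mathbb E\,\mathrm{KL}(\rho_k^*)\le2\mathcal C.$$

Now repeat the calculation of (15) with $J$ in place of $A$. The scalars are centred, the vectors are Brownian increments, and each displacement adds $O^*(\sqrt N\delta_l|e_l|)$. Apart from these additions,
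$$\mathbb E\,\tilde D_{l+1}\cdot J\tilde D_l=N\sqrt{\frac{\delta_l}{\delta_{l+1}}}\int_{t_l}^{t_{l+1}}\chi+O^*(\eta_l),\qquad\mathbb E\,\tilde D_l\cdot J\tilde D_l=O^*(\eta_l).$$
All other cross terms vanish, including those with $M_j$.

The integrals sum to $N(\mathcal E(q)-\mathcal E(t_j))+O^*(Nd_j/k)$, and the $\eta_l$ sum to $O^*(k\sqrt{d_j})$. By Cauchy–Schwarz, the displacements contribute $O^*(\sqrt{d_jK_j\mathcal C})$. The last draw changes the mean energy only through the diagonal of $J$, by $O^*(\sqrt Nd_k)$. Adding these estimates gives the lemma. ∎

The second bound uses the generalized TAP functional of Chen, Panchenko and Subag [15].

**Lemma 6.** If $n_j>1$, then $\mathbb EH_J(\bar M_j)\le N\mathcal E(\bar t_j)+O^*(N^{1/3})$.

*Proof.* For $|y|\le1$ put
$$\Lambda(t,y)=\inf_x(\Phi(t,x)-xy),\qquad\ell(t,y)=\Lambda(t,y)-\tfrac12\chi(t)y^2 .$$
Define $U$ by $U(t,m(t,x))=u(t,x)$. Then
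$$\partial_t\ell=-U/2,\qquad \partial_y^2\ell=-1/U-\chi,\qquad \partial_yU=u'/u,\qquad\partial_tU=\frac{u'^2}{2u}-\frac{u''}2-\gamma u^2.$$
By Lemma 1(b), $\ell$ is uniformly $\frac12$-Hölder in $y$. By Lemma 1(c),
$$|\partial_yU|\lesssim d^{-1/2},\qquad|\partial_tU|\lesssim U/d\qquad\text{wherever }U\ge N^{-10}. \tag{16}$$

For $y\in[-1,1]^N$ let $F_t(y)=\sum_i\ell(t,y_i)+\frac N2\mathcal E(t)$. We first show that
$$\mathbb E\max_{|y|^2\le Nq}\big[H_J(y)+F_{|y|^2/N}(y)\big]\le N\Phi(0,0)+O^*(N^{1/3}). \tag{17}$$

Fix $t$ and $\theta=N^{-1/3}$. Let $Y_t$ be the maximum of $H_J(y)+\sum_i\Lambda(t,y_i)$ on $|y|^2=Nt$. Let $\Phi^\theta$ solve the Parisi equation on $[0,t]$ with coefficient $\max(\gamma,\theta)$ and final value $\Phi(t,\cdot)$. Guerra's bound [16], in its form for exponential moments [17], is
$$\frac1{N\theta}\log\mathbb Ee^{\theta Y_t}\le\Phi^\theta(0,0)-\frac12\int_0^t\tau\max(\gamma,\theta)\,d\tau .$$

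To check it for these spins, take a finite set of $y$ and a step approximation of $\max(\gamma,\theta)$ starting at $\theta$. Use a Ruelle cascade with overlaps $Q\in[0,t]$, whose parameters are the step values divided by a large inverse temperature. Attach an independent copy of $H_J$ to each child of the root, and add a cascade field of covariance $NQ^2/2$. The resulting covariance exceeds that of a linear field, $Q\,y\cdot y'$, by $\frac N2(y\cdot y'/N-Q)^2$ within a child and by zero between children. The variances agree. Gaussian comparison and the limit of zero temperature give the bound, since $\sup_y(xy+\Lambda(t,y))=\Phi(t,x)$.

The Cole–Hopf formula on the interval where $\gamma<\theta$, followed by Girsanov's formula, gives
$$e^{\theta(\Phi^\theta(0,0)-\Phi(0,0))}=\mathbb E\Big[Z\exp\Big(\frac\theta2\int_0^t(\theta-\gamma)_+M_\tau^2\,d\tau\Big)\Big].$$
Here $Z$ is the stochastic exponential of $\int(\theta-\gamma)_+M\,dB$. Since $\mathbb EZ=1$, $\mathbb E|Z-1|=O(\theta)$ and $\mathbb EM_\tau^2=\tau$, we get
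$$\Phi^\theta(0,0)=\Phi(0,0)+\frac12\int_0^t\tau(\theta-\gamma)_+\,d\tau+O(\theta^2).$$
On $|y|^2=Nt$ we have $F_t(y)=\sum_i\Lambda(t,y_i)+\frac N2\int_0^t\tau\gamma\,d\tau$. Summing the exponential moments over a grid of $t$ with spacing $N^{-10}$ proves (17), with error $O(N\theta^2+\theta^{-1}\log N)$. Hölder continuity covers the other radii.

We now evaluate $F$ at $\bar M_j$. Write $d=d_j>N^{-2/9}$. In one coordinate, follow the martingale $y_\tau=\int_0^\tau\psi\,dM$ and the clock $\bar t(\tau)=\int_0^\tau\psi^2$, where $\psi=\psi_l$ on step $l$. With $\bar U=U(\bar t(\tau),y_\tau)$, the drift of $\ell(\bar t(\tau),y_\tau)$ is
$$-\frac{\psi^2}2\Big[2u_\tau+\chi(\bar t(\tau))\,u_\tau^2+\frac{(u_\tau-\bar U)^2}{\bar U}\Big].$$
Before $t_j$ the last term vanishes, and the mean drift is $-\frac32\chi$.

After $t_j$, stop if $M$ or $y$ moves by $N^\varepsilon\sqrt\omega\max(u_{t_j},N^{-10})$, for a small $\varepsilon>0$. Until then (16) bounds both diffusion coefficients by $2\max(u_{t_j},N^{-10})$, so stopping within time $\omega$ has negligible probability. If $u_{t_j}\ge2N^{-10}$, then (16) also shows that $u_\tau$ and $\bar U$ both equal $u_{t_j}(1+O^*(\sqrt{\omega/d}))$. The last term in the drift is then $O^*(u_{t_j}\omega/d)$. Otherwise, the change of $\ell$ and the first two drift terms are all $O(N^{-4})$. Consequently
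$$\mathbb EF_{\bar t_j}(\bar M_j)=N\big[\Phi(0,0)-\mathcal E(\bar t_j)\big]+O^*(N\omega^2/\sqrt d+1),$$
and the error is $O^*(N^{1/3})$.

Finally, $T=|\bar M_j|^2/N$ has mean $\bar t_j$ and deviates from it by $O^*(N^{-1/2})$. At $\bar t_j$, the derivative $\partial_tF_t(\bar M_j)$ has standard deviation $O^*(\sqrt{N/d})$. By (16) it is Lipschitz nearby with constant $O^*(Nd^{-3/2})$, up to a negligible additive error. Replacing $\bar t_j$ by $T$ therefore changes the mean by $O^*(d^{-3/2})=O^*(N^{1/3})$. Inserting $y=\bar M_j$ in (17) finishes the proof. ∎

## 4 Results

From now on $\sigma$ is the ground state of $J$, with a random overall sign. By symmetry it is uniform on $\{\pm1\}^N$.

**Proposition 7.** The coupling of Section 3 satisfies $\mathbb E\|J-A\|^2\lesssim k$. Moreover $S(\sigma|J^s)\lesssim Ns$.

*Proof.* Take the first choice in (14), so that $K\lesssim k$. If $n_j>1$, then $\sqrt{d_j}>N^{-1/9}$, and Lemma 6 and (5) give
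$$\Theta_j\lesssim N^{1/3}\le k\sqrt{d_j}.$$
If $n_j=1$, then $K_j\lesssim k$. No configuration beats $\sigma$, so Lemma 5 gives
$$\Theta_j\lesssim\sqrt{d_j}\,(k+\sqrt{k\mathcal C}).$$
By Lemma 4 and (6), $\mathcal C\lesssim k+\sqrt{k\mathcal C}$. Since $\mathcal C$ is finite, $\mathcal C\lesssim k$, and (9) gives the first claim.

For the second claim let $\sigma'$ be the ground state of $J^s$. The pair $(J,J^s)$ is exchangeable, so $S(\sigma|J^s)=S(\sigma'|J)$. Call this number $S$. Apply Lemmas 4 and 5 to $(J,\sigma')$ with all $n_j=1$. Optimality of $\sigma'$ gives
$$H_J(\tilde\sigma)-H_J(\sigma')\le\sqrt{\frac s{1-s}}\,\big(H_G(\sigma')-H_G(\tilde\sigma)\big).$$
Given $(J,\sigma')$, the configuration $\tilde\sigma$ is independent of $G$. In the expectation we may thus replace $G$ by $\bar G=\mathbb E[G|J,\sigma']$. The conditional mutual information of $G$ and $\sigma'$ given $J$ is at most $S$, so Talagrand's inequality gives $\mathbb E\|\bar G\|^2\le2S$. Also
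$$|H_{\bar G}(\sigma')-H_{\bar G}(\tilde\sigma)|\le\sqrt2\,\|\bar G\|\,|\sigma'-\tilde\sigma|.$$
Hence $\mathbb E[H_J(\tilde\sigma)-H_J(\sigma')]\le C\sqrt{NsSd_j}$. Summing with (6), we find for this pair
$$S+\mathcal C\lesssim\sqrt{NsS}+N/k+\sqrt{\mathcal CN/k}.$$
Therefore $S\lesssim Ns+N/k\lesssim Ns$. ∎

**Theorem.** Let $\varepsilon>0$ and let $N$ be large enough. With probability at least $1-\exp(-N^{4/9})$ over $J$, a single trial returns a ground state with probability at least $\exp(-N^{13/18+\varepsilon})$. Consequently, $\exp(N^{13/18+2\varepsilon})$ trials find a ground state with probability at least $1-2\exp(-N^{4/9})$.

*Proof.* We first round the reference program to accuracy $N^{-20}$. On $[0,\log^2N]$ replace $m_j$ by Taylor polynomials of a fixed large degree, on intervals of length $N^{-1/100}\sqrt{d_j}$. Beyond that range use the value 1, and extend oddly. Lemma 1(b) gives the required accuracy, and each number needs $O(\log N)$ bits. By (6) the program has $O^*(kN^{1/100})<\sqrt N$ bits. A trial therefore selects it with probability at least $2^{-\sqrt N}$.

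Rebuild $A$ from the same $X_j,z_j,W$ using the rounded program. The Gram matrix in Lemma 2 is well conditioned, so $A$ changes by $O^*(1)$ in norm. The relative entropy in (7) changes by $O^*(1)$ as well. We keep the name $A$.

Let $\alpha_\sigma(J)$ be the probability that the rounded sweep on $J$ outputs $\sigma$. We now have $\mathbb E\|J-A\|^2\lesssim k$, and the law of $(A,\sigma)$ has relative entropy $O^*(N/k)$ with respect to $\alpha_\sigma(J)\,\mathrm{GOE}(dJ)$.

For a function $0\le f\le1$ with positive mean, put $L_f(J)=-\log\mathbb E_Gf(J^s)$. Its gradient is $-\sqrt{(1-s)/s}$ times the mean of $G$ under the Gaussian law weighted by $f(J^s)$. That law has relative entropy at most $L_f$, so $\|\nabla L_f\|^2\le2L_f/s$. This is Hamilton's gradient estimate [18]. It shows that $\sqrt{L_f}$ is Lipschitz with constant $(2s)^{-1/2}$, and hence
$$L_f(J)\le2L_f(J')+\|J-J'\|^2/s . \tag{18}$$

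Form $A^s$ and $J^s$ with the same $G$. Let $\pi_\sigma(J)$ be $\frac12$ if $\sigma$ is a ground state of $J$, and 0 otherwise. By exchangeability, $\exp(-L_{\pi_\sigma}(J^s))$ is the conditional probability of $\sigma$ given $J^s$. Cross entropy bounds entropy, so (18) and Proposition 7 give
$$S(\sigma|A^s)\le\mathbb EL_{\pi_\sigma}(A^s)\le2S(\sigma|J^s)+\mathbb E\|J-A\|^2/s\lesssim Ns+k/s\lesssim N^{13/18}.$$

Perturbing the matrix cannot increase relative entropy. It turns $\alpha_\sigma(J)\,\mathrm{GOE}(dJ)$ into $\exp(-L_{\alpha_\sigma}(J))\,\mathrm{GOE}(dJ)$. Thus
$$\mathbb EL_{\alpha_\sigma}(A^s)\le S(\sigma|A^s)+O^*(N/k)\lesssim N^{13/18}.$$
By (18), the same bound holds with $J^s$ in place of $A^s$.

To pass from $J^s$ to $J$, condition on $\sigma$. The perturbation is the Ornstein–Uhlenbeck flow run for a time at most $s$. Along this flow, the squared transport distance is at most the elapsed time multiplied by the decrease in relative entropy [19]. Averaged over $\sigma$, that decrease is $S(\sigma|J^s)-S(\sigma|J)$. The two conditional laws can therefore be coupled at mean square distance $O^*(Ns^2)$. Another application of (18) gives
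$$\mathbb EL_{\alpha_\sigma}(J)\lesssim N^{13/18}.$$

The functions in a program are odd, so the sweep commutes with changes of sign of the spins. The conditional mean of $L_{\alpha_\sigma}(J)$ is thus the same for every $\sigma$. Given $\sigma$, the matrix $J$ is a standard Gaussian conditioned on a convex cone, and so it obeys Gaussian concentration [20]. Log-concavity of the disorder given a configuration is also central in Ref. [10]. We obtain
$$\mathbb P\Big(\sqrt{L_{\alpha_\sigma}(J)}>\mathbb E\sqrt{L_{\alpha_\sigma}(J)}+x\Big)\le e^{-sx^2}.$$
Take $x^2=N^{13/18}$, so that $sx^2=N^{4/9}$. Outside this event a trial succeeds with probability at least
$$2^{-\sqrt N}e^{-L_{\alpha_\sigma}(J)}\ge\exp(-N^{13/18+\varepsilon}).$$
The last statement of the theorem follows from the independence of the trials. ∎

## 5 Conclusion

We have proved that repeating a polynomial-time randomized procedure finds the exact ground state of the Gaussian SK model in time $\exp(N^{13/18+o(1)})$. The fraction of instances on which it can be unreliable is at most $\exp(-N^{4/9})$. For this procedure, that rules out the hidden fraction of very hard instances which the numerical tests of Ref. [2] could not exclude.

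The exponent balances the entropy $Ns$ created by the perturbation against the cost $k/s$ of reaching the reference matrix. It falls below $3/4$ because the leading discretization error cancels in Lemma 4, which permits $k\ll\sqrt N$.

The result is asymptotic, and we make no claim of a practical advantage at the sizes studied numerically. The algorithm does not certify its answer, and the proof does not cover $\pm J$ couplings. The best possible exponent and the running time of hysteretic optimization itself are not determined here.
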